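\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\def\bG{\mathbf{G}}\def\bT{\mathbf{T}}\def\bH{\mathbf{H}}\def\bS{\mathbf{S}}
\def\bB{\mathbf{B}}\def\bP{\mathbf{P}}\def\bL{\mathbf{L}}\def\bN{\mathbf{N}}\def\bA{\mathbf{A}}
\def\hG{\widehat{\mathbf{G}}}\def\hT{\widehat{\mathbf{T}}}\def\hB{\widehat{\mathbf{B}}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}
\def\bbA{\mathbb{A}}\def\bbF{\mathbb{F}}\def\bbG{\mathbb{G}}\def\bbQ{\mathbb{Q}}
\def\bbS{\mathbb{S}}\def\bbU{\mathbb{U}}\def\bbZ{\mathbb{Z}}\def\Tv{\mathbb{T}^{\vee}}
\def\lan{\langle}\def\ran{\rangle}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\unr}{unr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\pr}{pr}

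\swapnumbers
\newtheorem{Th}[subsubsection]{Theorem}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newtheorem{Pt}[subsubsection]{}

\title{\textbf{The center of the pro-$p$ Iwahori Hecke algebra\\ and the Emerton--Gee stack}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bG$ be a split reductive group, $F$ a $p$-adic field and $Z$ the center of the mod $p$ pro-$p$ Iwahori Hecke algebra of $\bG(F)$. We construct a stack which is finite over the Emerton--Gee stack of Langlands parameters for $\bG$, surjects onto $\Spec Z$, and has $Z$ as its ring of global functions. We also prove that the Hecke algebra of any Serre weight is the ring of functions on the normalized closure of the corresponding ordinary locus. For $GL_n$, this is the spectral mod $p$ Satake isomorphism for all non-Steinberg components of the Emerton--Gee stack. There is no hypothesis on $p$, on $F$ or on the weight.
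\end{abstract}

\tableofcontents

\section{Introduction}

Let $F/\bbQ_p$ be a finite extension with residue field $\bbF_q$, let $k=\overline{\bbF}_p$, and let $\bG$ be a split connected reductive group with maximal torus $\bT$. Denote by $Z$ the center of the pro-$p$ Iwahori Hecke algebra of $\bG(F)$ over $k$ and put $\Xi=\Spec Z$. One would like to describe $\Xi$ in terms of Galois representations. For $GL_2$, P\'epin and Schmidt \cite{PS25} map $\Xi$ onto a scheme of semisimple representations made of chains of projective lines. For general $\bG$, Schmidt \cite{S26} expresses $\Xi$ through the dual Vinberg monoid and obtains strata $\Xi_{\bL}$ indexed by the standard Levi subgroups. When $\bG=GL_n$ and $F$ is unramified, he attaches tame Galois representations to the generic part of each stratum. The strata are treated one at a time, and it is left open how they fit together on the Galois side.

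A parallel question comes from the categorical $p$-adic Langlands program. The irreducible components of the reduced Emerton--Gee stack for $GL_n$ are labelled by Serre weights $\sigma$ \cite{EG23}. The ring of functions on a component should be related to the Hecke algebra $\cH(\sigma)$, see \cite[7.9]{EGH22}. The two are isomorphic if $\sigma$ is sufficiently generic, by \cite{HJKLW} for unramified $F$ and by Lee \cite{Lee24} in general. Lee also embeds the first ring into the second for all non-Steinberg $\sigma$, and asks what happens for other groups. For non-generic weights, the isomorphism theorems known to us concern $GL_2$ over unramified fields, cf. \cite{GKKSW,KS24}.

\vskip5pt
We treat both questions by one construction. Let $\cX$ be the reduced Emerton--Gee stack of mod $p$ parameters for $\bG$. The parameters take values in the $C$-group, or in $\hG$ if this group has a twisting cocharacter, as $GL_n$ does. The torus part of a Borel-valued parameter is, up to a cyclotomic twist, a character of $\bT(F)$, and so defines a point of $\Xi$. Let $\cE\subset\cX\times\Xi$ be the Zariski closure of the pairs which arise in this way from general characters. It comes with two projections
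$$\cX\stackrel{\pi}{\longleftarrow}\cE\stackrel{h}{\longrightarrow}\Xi .$$
Our main result is the following (Thm. \ref{mainA}).

\vskip5pt
{\bf Theorem A.} {\it Let $\bG$, $F$ and $p$ be arbitrary.

(i) The morphism $\pi$ is finite and the morphism $h$ is surjective.

(ii) Pull-back along $h$ is an isomorphism $Z\simeq\Gamma(\cE,\cO_{\cE})$.

(iii) Let $\xi\in\Xi_{\bL}(k)$. Every parameter over $\xi$ factors through the standard parabolic subgroup whose Levi factor is dual to $\bL$. At least one of them is tame, lies in this Levi factor, and normalizes the maximal torus, on which Frobenius acts by an elliptic element of the Weyl group of $\bL$.}
\vskip5pt

Thus a parameter determines finitely many characters of $Z$, every character occurs, and irreducible parameters give only supersingular characters. Part (ii) recovers $\Xi$ together with the way its irreducible components meet.

These components are indexed by the characters $\chi$ of $\bT(\bbF_q)$. Let $\cC_\chi\subset\cX$ be the closure of the general Borel-valued parameters of type $\chi$. For $GL_n$, the $\cC_\chi$ are exactly the non-Steinberg irreducible components of $\cX$. Our second result is Thm. \ref{mainB}.

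\vskip5pt
{\bf Theorem B.} {\it Let $\bG$, $F$ and $p$ be arbitrary, and let $\sigma$ be any Serre weight, with highest weight character $\chi$. Then $\cC_\chi$ is irreducible, and its normalization $\widetilde{\cC}_\chi$ satisfies
$$\cH(\sigma)\simeq\Gamma(\widetilde{\cC}_\chi,\cO).$$
On the ordinary locus, this isomorphism is the mod $p$ Satake transform followed by evaluation on the torus part of the parameter.}
\vskip5pt

The normalization cannot be omitted (Rem. \ref{necessary}). For $GL_n$ we make the tame points of Theorem A explicit, over all strata and without genericity (Prop. \ref{explicit}). The Coxeter parameters used in \cite{S26} are among them. They thus appear as successive limits of ordinary representations in the Emerton--Gee stack.

We do not treat the Steinberg components of $\cX$, nor the full noncommutative Hecke algebra. For groups other than $GL_n$ we do not prove that $\cC_\chi$ is maximal among the irreducible closed substacks of $\cX$; see \cite{Lin26} for results on the components in that case.

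\vskip5pt
The proofs take place in characteristic $p$ and use no local models, which is why no genericity is needed. There are two main ingredients. First, in a family of \'etale $\varphi$-modules, the eigenvalues of Frobenius satisfy a monic equation over the base. Applied to highest weight lines, this shows that Hecke operators are integral over $\cO_{\cX}$. Second, any tame parameter of a maximal Levi subgroup can be degenerated along a root of maximal level. The root can always be placed at depth at most $1$, while the Galois action tolerates any depth smaller than $ep/(p-1)$, where $e$ is the ramification index.

Several ideas are borrowed. The definition of $\cE$ imitates that of the trianguline variety \cite{BHS17}. Bounding the ring of functions by restricting to split parameters is Lee's strategy, and (iii) extends his results on parabolic structures for generic weights. The construction of Galois actions by successive approximation is that of Caruso and Liu \cite{CL11}, cf. \cite[4.5]{EG23}. The family in \ref{GL2family} is modelled on the Breuil--Kisin modules with tame descent data of \cite{CEGS}. Other families in rank two are found in \cite{GK24}.

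\vskip5pt
Section 2 recalls the structure of $Z$ and of $\cH(\sigma)$. In section 3 we define $\cE$ and prove finiteness, birationality and the parabolic structure. Section 4 constructs the degenerations. In section 5 we compute the global functions and discuss $GL_n$.

\vskip5pt
{\it Notation.} We fix $\bbF_q\subset k$ and a uniformizer $\varpi$ of $F$, and write $q=p^f$. Let $\cG_F\supset I_F$ be the absolute Galois group and its inertia subgroup. Class field theory sends uniformizers to geometric Frobenius elements, and $\unr(t)$ is the unramified homomorphism sending geometric Frobenius to $t$. Let $\varepsilon$ be the mod $p$ cyclotomic character and $\omega(\tau)=\tau(\varpi^{1/(q-1)})/\varpi^{1/(q-1)}\in\bbF_q^\times$. On $I_F$ one has $\varepsilon=\omega^{\tilde e}$ with $\tilde e=e(q-1)/(p-1)$.

\section{The dual Vinberg monoid and the center}

\subsection{The standard scheme}

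\begin{Pt}
Let $\hT\subset\hB\subset\hG$ be the dual torus, a Borel subgroup and the dual group, over $k$. Let $W$ be the Weyl group, $\Delta$ the set of simple roots of $\hG$, and $X=X^*(\hT)=X_*(\bT)$. For $I\subset\Delta$, let $X_I^+$, resp. $I^\perp$, be the set of $\lambda\in X$ with $\lan\lambda,\alpha^\vee\ran\geq0$, resp. $\lan\lambda,\alpha^\vee\ran=0$, for all $\alpha\in I$. Put
$$\bbU_I=\Spec k[X_I^+],\qquad \bbS_I=\Spec k[I^\perp],\qquad X^+=X_\Delta^+,\qquad\bbU=\bbU_\Delta .$$
The $\bbU_I$ are open in the toric variety $\bbU$, and $\bbU_\emptyset=\hT$. We embed $\bbS_I$ in $\bbU_I$ as the common zero locus of the $e^\lambda$ with $\lambda\in X_I^+\setminus I^\perp$. The $\bbS_I$ are the $\hT$-orbits in $\bbU$. These are the schemes of the appendix of \cite{S26}, except that we use the dominant chamber.
\end{Pt}

\subsection{Hecke algebras}

\begin{Pt}
The zero fibre $V_0$ of the toral part of the Vinberg monoid has a coordinate ring with basis $E(\lambda)$, $\lambda\in X$. One has $E(\lambda)E(\lambda')=E(\lambda+\lambda')$ if $\lambda,\lambda'$ lie in a common closed chamber, and the product is zero otherwise. The dominant chamber defines an irreducible component $\bbU\subset V_0$. Put
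$$\Tv=\Hom(\bT(\bbF_q),k^\times)=\Hom(\bbF_q^\times,\hT(k)).$$
Vign\'eras' description of the center \cite{V14,V16}, in the form given in \cite[\S5]{S26}, reads $\Xi=(\Tv\times V_0)/W$. For $\chi\in\Tv$, let $j_\chi:\bbU\to\Xi$ be the finite morphism induced by $\{\chi\}\times\bbU$. The stratum of $\Xi$ attached to the Levi subgroup of type $I$ is $\bigcup_\chi j_\chi(\bbS_I)$.
\end{Pt}

\begin{Lem}\label{center}
The maps $j_\chi^*$ identify $Z$ with the ring of tuples $(g_\chi)\in\prod_\chi k[X^+]$ such that $g_\chi=g_{s_\alpha\chi}$ on $\bbS_{\{\alpha\}}$ for all $\chi\in\Tv$ and $\alpha\in\Delta$.
\end{Lem}
\begin{proof}
An element of $Z$ is a finite sum $\sum a_{\chi,\lambda}1_\chi E(\lambda)$ with $a_{w\chi,w\lambda}=a_{\chi,\lambda}$. It is determined by the coefficients with $\lambda\in X^+$. These are subject only to $a_{w\chi,\lambda}=a_{\chi,\lambda}$ for $w$ fixing $\lambda$. The stabilizer of a dominant $\lambda$ is generated by the simple reflections $s_\alpha$ with $\lan\lambda,\alpha^\vee\ran=0$.
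\end{proof}

\begin{Pt}\label{satake}
A Serre weight $\sigma$ is an irreducible representation of $\bG(\bbF_q)$ over $k$. Let $\chi\in\Tv$ be the character of its highest weight line, and let $\cH(\sigma)$ be the endomorphism algebra of its compact induction from $\bG(o_F)$ to $\bG(F)$. By \cite[Thm. 1.2]{H11}, the Satake transform identifies $\cH(\sigma)$ with the part of the Hecke algebra of $(\bT(F),\chi)$ supported on antidominant elements. Sending the basis function at $\lambda(\varpi)^{-1}$ to $e^\lambda$, we get $\cH(\sigma)\simeq k[X^+]=\cO(\bbU)$.
\end{Pt}

\section{The closure of the ordinary locus}

\subsection{Families of Galois parameters}

\begin{Pt}
Let $(\bH,\eta)$ be either the $C$-group $\hG\rtimes\bbG_m$ with the inclusion $\eta$ of $\bbG_m$, or the group $\hG$ with a cocharacter $\eta$ of $\hT$ pairing to $1$ with all simple roots, if there is one. In both cases $\lan\alpha,\eta\ran=1$ for $\alpha\in\Delta$. The group $\bH$ has maximal torus $\bS=\hT\,\eta(\bbG_m)$, Borel subgroup $\bB=\hB\bS$, and the same root system as $\hG$. We write $\bP_I=\bL_I\bN_I$ for its standard parabolic subgroups and $W_I$ for the Weyl group of $\bL_I$. The pair $(\bL_I,\eta)$ is again of the above kind, so our constructions apply to it.

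A {\it parameter} is a continuous homomorphism $\cG_F\to\bH(k)$. For $\chi\in\Tv$ and $t\in\hT(k)$, let $\psi_{\chi,t}:\cG_F\to\hT(k)$ correspond to the homomorphism on $F^\times$ which is $\chi$ on units and sends $\varpi$ to $t$. Put
$$\theta_{\chi,t}=\psi_{\chi,t}\cdot\eta(\varepsilon):\cG_F\longrightarrow\bS(k).$$
\end{Pt}

\begin{Pt}
Let $\Gamma$ be the Galois group and $\bbF'$ the residue field of the cyclotomic $\bbZ_p$-extension of $F$. For a $k$-algebra $A$, the ring $\bA_A=(\bbF'\otimes_{\bbF_p}A)((T))$ carries $A$-linear actions of $\varphi$ and $\Gamma$, with $\varphi(T)=T^p$. For a linear algebraic group $Q$, a {\it $Q$-family} over $A$ is a $Q$-torsor $D$ on $\bA_A$ with commuting semilinear actions of $\varphi$ and $\Gamma$, such that the module $V(D)$ associated with each representation $V$ of $Q$ is an \'etale $(\varphi,\Gamma)$-module. We use the following facts.

(a) Families over $k$ are the same as $Q$-valued parameters up to conjugacy. We use the covariant equivalence, so the module of $\unr(c)$ has a basis $v$ with $\varphi^fv=cv$.

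(b) The $\bH$-families form a formal algebraic stack. Its underlying reduced stack $\cX=\cX_{\bH}$ is algebraic and locally of finite type over $k$. See \cite{EG23} for $GL_n$ and \cite{Lin23,M24} in general.

(c) For $A$ of finite type, the Herr complex of an \'etale $(\varphi,\Gamma)$-module $M$ is perfect of amplitude $[0,2]$ and commutes with base change. It computes Galois cohomology if $A$ is finite over $k$, and $H^1$ classifies extensions \cite[5.1]{EG23}. In particular $H^2(M)$ is finitely generated and commutes with base change.
\end{Pt}

\begin{Pt}
Let $\bP=\bL\bN$ be a standard parabolic subgroup. Filter $\bN$ by the {\it level} of the roots, that is, by the sum of their coefficients at the simple roots outside $\bL$. The graded pieces $V$ are vector groups on which $\bP$ acts linearly through $\bL$ \cite[XXVI, 2.1]{SGA3}. We call an $\bL$-valued parameter {\it unobstructed} if $H^2(\cG_F,V)=0$ for all these $V$. By (c), this is an open condition in families.
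\end{Pt}

\begin{Lem}\label{lifting}
Let $D$ be an $\bL$-family with unobstructed fibres over an affine $k$-scheme $S$ of finite type. There is a $\bP$-family over some $S\times\bbA^d$ with Levi part $D$ such that, for each $s\in S(k)$, every $\bP$-valued parameter with Levi part $D_s$ occurs over $\{s\}\times\bbA^d$.
\end{Lem}
\begin{proof}
By induction along the filtration, it suffices to lift a family $D'$ over $S=\Spec A$ along an extension of groups whose kernel is a graded piece $V$. Put $M=V(D')$. As $\Spec\bA_A$ is affine, the underlying torsor lifts, and so do the actions of $\varphi$ and of a topological generator of $\Gamma$. The failure of these two lifts to commute is an element of $M$. Changing the lifts by a pair in $M\oplus M$ changes it by the differential of the Herr complex. The module $H^2(M)$ has zero fibres, hence vanishes, so we can make the lifts commute. The action of $\Gamma$ is then continuous, because all associated modules are successive extensions of continuous ones \cite[5.1]{EG23}.

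The lifts of $D'$ form a torsor under $H^1(M)$, which commutes with base change since $H^2(M)=0$. Choose cocycles $c_1,\dots,c_d$ generating $H^1(M)$, and modify our lift by $\sum y_ic_i$, where the $y_i$ are the coordinates of $\bbA^d$.
\end{proof}

\subsection{Definition of the stack $\cE$}

Fix $\chi\in\Tv$. Let $\hT^\circ\subset\hT$ be the dense open set of those $t$ with $\beta\circ\theta_{\chi,t}\neq\varepsilon$ for all positive roots $\beta$. By Tate duality, these $\theta_{\chi,t}$ are unobstructed for $\bB$.

\begin{Def}
An {\it ordinary pair} of type $\chi$ is a pair $(\rho,t)$, where $t\in\hT^\circ(k)$ and $\rho$ is a $\bB$-valued parameter with torus part $\theta_{\chi,t}$. Let
$$\cE_\chi\subset\cX\times\bbU\qquad\text{and}\qquad\cC_\chi\subset\cX$$
be the reduced closures of the set of ordinary pairs and of its image in $\cX$. Let $\cE\subset\cX\times\Xi$ be the reduced union of the images of the $\cE_\chi$ under ${\rm id}\times j_\chi$. In each case we denote the two projections by $\pi$ and $h$. The same construction for $\bL_I$ gives $\cE^I_\chi\subset\cX_{\bL_I}\times\bbU_I$.
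\end{Def}

\begin{Pt}\label{basic}
By \ref{lifting} there is a morphism $Y=\hT^\circ\times\bbA^d\to\cE_\chi$, coming from a $\bB$-family, whose image on $k$-points is the set of ordinary pairs. Hence $\cE_\chi$ and $\cC_\chi$ are irreducible and of finite type. Moreover, $\cE_\chi$ does not change if we shrink $\hT^\circ$. We note three consequences.

(a) The inclusion $\bL_I\subset\bH$ induces a morphism $\cE^I_\chi\to\cE_\chi$.

(b) If $z\in\hT(k)$ is central in $\bH$, then $(\rho,\xi)\mapsto(\rho\cdot\unr(z),z\xi)$ preserves $\cE_\chi$.

(c) Let $y\in\cE_\chi(k)$ and let $Y'\subset Y$ be open and dense. There are a smooth affine curve $C$, a point $c\in C(k)$ and a morphism $C\to\cE_\chi$ which sends $c$ to $y$ and factors through $Y'$ on $C\setminus\{c\}$. Indeed, in a smooth chart, take a curve through $y$ whose generic point lies in the dense constructible image of $Y'$, and normalize it in a finite extension over which this point lifts.
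\end{Pt}

\subsection{Frobenius eigenvalues}

\begin{Lem}\label{eigen}
Let $M$ be an \'etale $\varphi$-module over $\bA_A$. Consider a homomorphism from $A$ to a field $K$, a scalar $c\in K^\times$, and a nonzero $v\in M\otimes_{\bA_A}\bA_K$ with $\varphi^fv=cv$.

(i) There is a monic polynomial over $A$, depending only on $M$, which vanishes at every such $c$.

(ii) If $A$ is a discrete valuation ring with fraction field $K$, and $c\in A^\times$, then $v\in M\otimes_AK$.
\end{Lem}
\begin{proof}
Regard $M$ as a projective $A((T))$-module and write it as a direct summand of $A((T))^d$. Let $\phi$ be the substitution $T\mapsto T^q$ in each coordinate. Since $M$ is \'etale, there are matrices $P,P'$ over $A((T))$ with $\varphi^f(m)=P\phi(m)$ and $\phi(m)=P'\varphi^f(m)$ for $m\in M$, and these formulas persist after base change. Let $N\geq0$ bound the poles of $P$ and $P'$. If $v$ has $T$-adic order $i$, then $i\geq qi-N$ and $qi\geq i-N$. So $|i|\leq N$.

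Let $\pr$ be the projection onto the finite free $A$-module $\Lambda=\bigoplus_{|j|\leq N}A^dT^j$. The terms of $v$ of degree $>N$ contribute to $P\phi(v)$ only in degrees $>N$. Hence $\pr(v)$ is a nonzero eigenvector, with eigenvalue $c$, of the $A$-linear endomorphism $\pr\circ P\phi$ of $\Lambda$. Its characteristic polynomial proves (i).

For (ii), the equation $v=c^{-1}P\phi(v)$ expresses each coefficient $v_j$ with $j>N$ as an $A$-linear combination of the entries of coefficients $v_i$ with $i\leq(j+N)/q<j$. So the coefficients of $v$ have bounded denominators.
\end{proof}

\begin{Pt}\label{weyl}
Extend each $\lambda\in X^+$ to a character of $\bS$, and let $V_\lambda$ be the Weyl module of $\bH$ with this highest weight. The highest weight space is a $\bB$-stable line. If $I$ is the set of $\alpha\in\Delta$ with $\lan\lambda,\alpha^\vee\ran=0$, this line defines a closed immersion $\bH/\bP_I\to\mathbb{P}(V_\lambda)$ \cite[II.8.5]{J03}. For an $\bH$-family $D$ put
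$$M_\lambda(D)=V_\lambda(D)\otimes(\lambda\circ\theta_{\chi,1})^{-1}.$$
If $D$ comes from a $\bB$-family with torus part $\theta_{\chi,t}$, then $M_\lambda(D)$ contains the module of $\unr(\lambda(t))$.
\end{Pt}

\begin{Prop}\label{finite}
The morphism $\pi:\cE_\chi\to\cC_\chi$ is finite, and is an isomorphism over a dense open substack.
\end{Prop}
\begin{proof}
Let $\Spec A\to\cC_\chi$ be a smooth chart, with family $D$. Its pull-back to $\cE_\chi$ is the spectrum of a reduced quotient $B$ of $A\otimes k[X^+]$, in which the ordinary pairs are dense. For $\lambda\in X^+$, apply \ref{eigen}(i) to $M_\lambda(D)$. We get a monic polynomial over $A$ whose value at $e^\lambda$ vanishes at all ordinary pairs, hence in $B$. As $X^+$ is finitely generated, $\pi$ is finite. It is dominant, hence surjective.

Fix a finite set of generators of $X^+$. Call an ordinary pair $(\rho,t)$ {\it general} if

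(1) for every simple root $\alpha$, the class defined by $\rho$ in $H^1(\cG_F,\alpha\circ\theta_{\chi,t})$ is nonzero;

(2) for every generator $\lambda$, the character $\lambda\circ\theta_{\chi,t}$ has multiplicity one in $V_\lambda\circ\rho$.

\noindent Condition (2) holds for $t$ in a dense open set. Where $\alpha\circ\theta_{\chi,t}\neq1,\varepsilon$, the groups in (1) form a vector bundle of rank $[F:\bbQ_p]$. The class of $\rho$ is a section of it on $Y$, which is nonzero since every class lifts to $\bB$. So both conditions hold on a dense open subset of $Y$. As $\pi$ is finite, there is a dense open substack of $\cC_\chi$ over which all $k$-points of $\cE_\chi$ are general ordinary pairs. We show that each fibre over this substack is a single reduced point. Then $\pi$ is a surjective closed immersion there, hence an isomorphism.

Suppose that $(\rho,t)$ is general and that $g^{-1}\rho g$ is $\bB$-valued, with $g\in\bB w\bB$. After conjugation by $\bB$, the image of $\rho$ lies in $\bB\cap w\bB w^{-1}$. If $w\neq1$, this group misses some simple root subgroup, contradicting (1). So $g\in\bB$, and $\rho$ determines $t$.

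It remains to show that the fibre has no nonzero tangent vector. Work on a smooth chart of $h^{-1}(\hT)\subset\cE_\chi$, with family $D$. For a generator $\lambda$, consider
$$H^2\big(M_\lambda(D)^\vee\otimes\unr(e^\lambda)\otimes\varepsilon\big).$$
By Tate duality this module has nonzero fibres at all ordinary pairs. The chart is reduced, so the zeroth Fitting ideal of the module vanishes. Its pull-back to any point with values in $k[y]/(y^2)$ therefore has length at least $2$.

Take such a point in the fibre of $\pi$ at $\rho$. It is given by a deformation $t'$ of $t$. Put $\vartheta=\lambda\circ\theta_{\chi,t'}$, a two-dimensional representation over $k$. By Tate duality, $\Hom_{k[\cG_F]}(\vartheta,V_\lambda\circ\rho)$ has dimension at least $2$. If $\lambda(t')\neq\lambda(t)$, then $\vartheta$ is a nonsplit self-extension of $\lambda\circ\theta_{\chi,t}$, and (2) shows that this dimension is at most $1$. So $\lambda(t')=\lambda(t)$ for all generators, and $t'=t$.
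\end{proof}

\subsection{Parabolic structure}

\begin{Prop}\label{parabolic}
Let $I\subset\Delta$ and $\xi\in\bbU_I(k)$.

(i) If $(\rho,\xi)\in\cE_\chi$, then $\rho$ is conjugate to a $\bP_I$-valued parameter whose Levi part $\rho_I$ satisfies $(\rho_I,\xi)\in\cE^I_\chi$.

(ii) If $(\rho_I,\xi)\in\cE^I_\chi$ and $\rho_I$ is unobstructed, then $(\rho,\xi)\in\cE_\chi$ for every $\bP_I$-valued parameter $\rho$ with Levi part $\rho_I$.
\end{Prop}
\begin{proof}
(i) Choose a curve through $(\rho,\xi)$ as in \ref{basic}(c). Let $R$ be its complete local ring at $c$ and $K$ the fraction field. We obtain an $\bH$-family $D$ over $R$ and a point $t\in\bbU_I(R)\cap\hT(K)$. Over $K$, the family has a reduction to $\bB$ with torus part $\theta_{\chi,t}$.

Choose $\lambda\in X^+$ orthogonal to exactly the simple coroots in $I$. Then $\lambda(t)\in R^\times$. By \ref{eigen}(ii), the highest weight line in $M_\lambda(D_K)$ is generated by an element of $M_\lambda(D)$. By \ref{weyl}, the induced section of $D/\bP_I$ over $\bA_K$ is therefore defined over the total ring of fractions of $\bA_R$. Now $\bA_R$ is a finite product of copies of the principal ideal domain $R((T))$, and $D/\bP_I$ is proper. So the section extends to $\bA_R$. It is stable under $\varphi$ and $\Gamma$, because this is so over $\bA_K$.

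Thus $D$ comes from a $\bP_I$-family over $R$. Its Levi part and $t$ define a morphism $\Spec R\to\cX_{\bL_I}\times\bbU_I$. The generic point maps to the closed substack $\cE_\chi^I$, and hence so does the closed point.

(ii) Choose a curve $C\to\cE^I_\chi$ sending $c$ to $(\rho_I,\xi)$, and all other points to ordinary pairs for $\bL_I$ lying over $\hT^\circ$. After shrinking $C$, all fibres are unobstructed. Lemma \ref{lifting} gives a morphism $C\times\bbA^d\to\cX\times\bbU$ whose image contains $(\rho,\xi)$. All $k$-points of $(C\setminus\{c\})\times\bbA^d$ map to ordinary pairs, so the morphism factors through $\cE_\chi$.
\end{proof}

\section{Degenerations of tame parameters}

\subsection{Galois actions on $\varphi$-modules}

\begin{Pt}
Let $\mathbb{C}^\flat$ be the tilt of the completed algebraic closure of $F$. Put $u=\varpi^\flat$ and fix compatible rational powers of $u$. For $\tau\in\cG_F$, the element $z_\tau=\tau(u)/u$ is a system of $p$-power roots of unity. Hence
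$$z_\tau\equiv1\bmod u^{r_F},\qquad\text{where }\ r_F=\frac{ep}{p-1}>1 .$$
The element $\tau(u^{1/(q-1)})/u^{1/(q-1)}$ reduces to $\omega(\tau)$.

In this section we construct families over a large enough finite field $\bbF\supset\bbF_q$ and then extend scalars to $k$. Let $A$ be an $\bbF$-algebra of finite type, $\cO$ the $u$-adic completion of $\cO_{\mathbb{C}^\flat}\otimes_{\bbF_p}A$, and $\cK=\cO[1/u]$. By \cite[Prop. 2.7.8]{EG23}, extension of scalars is an equivalence from \'etale $(\varphi,\Gamma)$-modules with $A$-coefficients to \'etale $(\varphi,\cG_F)$-modules over $\cK$. It is an exact tensor equivalence.

The ring $\cO$ is a product of $\cG_F$-stable factors $\cO_j$, $j\in\bbZ/f$. We number them so that $\varphi(\cO_{j+1})=\cO_j$ and $\cO_0$ belongs to the inclusion $\bbF_q\subset\bbF$. One may equally well work with $\varphi^f$ on $\cO_0$. We let $(\cO,\phi)$ stand for either $(\cO,\varphi)$ or $(\cO_0,\varphi^f)$. An $\bH$-family is then defined by a {\it Frobenius matrix} $P\in\bH(\cK)$ and a continuous cocycle $\tau\mapsto G_\tau\in\bH(\cK)$ with
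\begin{equation}\label{commute}
P\phi(G_\tau)=G_\tau\,\tau(P).
\end{equation}
In the basis $g\in\bH(\cK)$ these become $g^{-1}P\phi(g)$ and $g^{-1}G_\tau\tau(g)$. For rational $r>0$, let $K_r$ be the kernel of $\bH(\cO)\to\bH(\cO/u^r)$. The sign $\equiv$ means congruence modulo $u^r$ for some $r>0$.
\end{Pt}

\begin{Lem}\label{action}
Let $P\in\bH(\cK)$ and $g\in\bS(\cK)$, and suppose that $d_\tau:=g^{-1}\tau(g)\in\bS(\cO)$ for all $\tau$. Put $P'=g^{-1}P\phi(g)$. Assume that there are $r,s>0$ such that

(a) $P'\phi(K_{r'})P'^{-1}\subset K_{r'+s}$ for all $r'\geq r$;

(b) $g^{-1}P\tau(P)^{-1}g\in K_r$ for all $\tau\in\cG_F$.

\noindent Then (\ref{commute}) has a unique solution $G_\tau\in gK_rg^{-1}$, and this is a continuous cocycle. In the basis $g$, the cocycle is $\equiv d_\tau$.
\end{Lem}
\begin{proof}
Put $\Theta(G)=P\phi(G)P^{-1}$ and $B_\tau=P\tau(P)^{-1}$. The equation reads $G_\tau=\Theta(G_\tau)B_\tau$. By (a), $\Theta$ is a contracting endomorphism of the complete group $gK_rg^{-1}$. So the unique solution is $\lim_i\Theta^i(B_\tau)\cdots\Theta(B_\tau)B_\tau$. The convergence is uniform in $\tau$, which gives continuity. The group $gK_rg^{-1}$ is Galois stable, so uniqueness gives the cocycle relation. Finally, $g^{-1}G_\tau\tau(g)=(g^{-1}G_\tau g)d_\tau$.
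\end{proof}

\begin{Lem}\label{rigid}
Let $A=\bbF$ and let $\bL$ be a reductive group. Consider two $\bL$-families with Frobenius matrices $\ell_1z$, $\ell_2z$ and cocycles $G_{1,\tau}$, $G_{2,\tau}$. Suppose that $z\in\bL(\cK)$ is central, that $\ell_i,G_{i,\tau}\in\bL(\cO)$, and that $\ell_1\equiv\ell_2$ and $G_{1,\tau}\equiv G_{2,\tau}$. Then the two families are isomorphic.
\end{Lem}
\begin{proof}
The map $y\mapsto\ell_1\phi(y)\ell_2^{-1}$ is a contraction on the set of $y\equiv1$, and has a unique fixed point $y$ there. This $y$ intertwines the Frobenius matrices. By (\ref{commute}), so does $G_{1,\tau}\tau(y)G_{2,\tau}^{-1}\equiv1$. The two elements are therefore equal, which means that $y$ is Galois equivariant.
\end{proof}

\begin{Pt}\label{tame}
Let $\phi=\varphi^f$. Let $\dot w\in\bH(k)$ normalize $\bS$, with image $w\in W$, and let $\mu\in X_*(\bS)$. The formulas
$$P=\dot w\,\mu(u)^{-1},\qquad G_\tau=\prod_{i\geq0}(w^{i+1}\mu)\big(z_\tau^{q^i}\big)\in\bS(\cO)\cap K_{r_F}$$
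satisfy (\ref{commute}) and define a parameter $\rho(\dot w,\mu)$. Put
$$b=(q-w^{-1})^{-1}\mu=\sum_{i\geq0}q^{-i-1}w^{-i}\mu\ \in X_*(\bS)\otimes\bbQ .$$
In the basis $b(u)$, the Frobenius matrix is the constant $\dot w$ and the cocycle is $\equiv b(u)^{-1}\tau(b(u))$. Hence $\rho(\dot w,\mu)$ is tame and normalizes $\bS$. Its geometric Frobenius maps to $w$, and its inertial type is the reduction of $\tau\mapsto b(u)^{-1}\tau(b(u))$. For $\dot w\in\bS(k)$ one finds $\rho(\dot w,\mu)=\mu(\omega)\unr(\dot w)$.
\end{Pt}

\subsection{Degeneration along a root}

For a root $\beta$, let $\iota_\beta:SL_2\to\bH$ be the corresponding homomorphism and $\dot s_\beta=\iota_\beta\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{Prop}\label{degenerate}
Let $\Delta=I\sqcup\{\alpha\}$ and $\bP=\bP_I=\bL\bN$. Let $\beta$ be a root in which $\alpha$ has the largest possible coefficient. Let $\dot w,\mu,b$ be as in \ref{tame}, with $\dot w\in\bL(k)$. Choose $m\in\bbZ$ such that
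$$0<\delta:=\lan\beta,b\ran+m<r_F,$$
which is possible since $r_F>1$. Then there is an $\bH$-family over $\bbA^1$ with the following fibres. At $x\neq0$, it is $\bP$-valued with Levi part $\rho(\beta^\vee(x)\dot w,\mu)$. At $x=0$, it is $\rho(\dot s_\beta\dot w,\mu-mw^{-1}\beta^\vee)$.
\end{Prop}
\begin{proof}
Take $A=\bbF[x]$, $\phi=\varphi^f$ and
$$P=\iota_\beta\begin{pmatrix}x&-u^{-m}\\u^m&0\end{pmatrix}\dot w\,\mu(u)^{-1}.$$
Choose a rational cocharacter $\nu$ of $\bS$ which kills $I$ and satisfies $\lan\beta,\nu\ran=\delta$. Then $w\nu=\nu$, the roots of $\bN$ are positive on $\nu$, and $|\lan\gamma,\nu\ran|\leq\delta$ for every root $\gamma$, by the choice of $\beta$. Put $g=(b-\nu)(u)$ and $z=\nu(u)^{1-q}$. The element $z$ is central in $\bL$. Since $\lan\beta,b-\nu\ran=-m$, we get
$$P'=g^{-1}P\phi(g)=c(x)\,\dot w\,z,\qquad c(x)=\iota_\beta\begin{pmatrix}x&-1\\1&0\end{pmatrix}.$$

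{\it The Galois action.} We check \ref{action} with $r=r_F$. A congruence subgroup is the product of its torus part and its root parts. Conjugation by $z$ lowers the valuation of each root coordinate by at most $(q-1)\delta$, and $c(x)\dot w\in\bH(\cO)$ normalizes every $K_{r'}$. So $P'\phi(K_{r'})P'^{-1}\subset K_{qr'-(q-1)\delta}$ for $r'\geq r_F$. This is (a), with $s=(q-1)(r_F-\delta)$. Condition (b) holds because
$$g^{-1}P\tau(P)^{-1}g=c(x)\cdot(w\mu)(z_\tau)\cdot\iota_\beta\begin{pmatrix}x&-z_\tau^{-m}\\z_\tau^m&0\end{pmatrix}^{-1}.$$
We obtain a family, whose cocycle $G'_\tau$ in the basis $g$ is $\equiv d_\tau=g^{-1}\tau(g)$. At $x=0$ one has $P=\dot s_\beta\dot w\,(\mu-mw^{-1}\beta^\vee)(u)^{-1}$. By uniqueness, the cocycle there is that of \ref{tame}.

{\it The fibre at $x\neq0$.} Enlarge $\bbF$ so that it contains $x$, and take $A=\bbF$. Let $\bN^-$ be opposite to $\bN$, and regard it as the big cell of $\bH/\bP$. Frobenius sends $y\in\bN^-(\cO)$ to the point
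$$c(x)\,\dot w\,\big(z\phi(y)z^{-1}\big)\,\bP .$$
Conjugation by $z$ multiplies all root coordinates of $\bN^-$ by positive powers of $u$. So this point is congruent to $c(x)\bP=\iota_\beta\left(\begin{smallmatrix}1&0\\1/x&1\end{smallmatrix}\right)\bP$, and lies in $\bN^-(\cO)$. For the same reason, Frobenius is a contraction of $\bN^-(\cO)$. Let $y$ be its unique fixed point. The Galois action preserves $\bN^-(\cO)$, since $G'_\tau\equiv d_\tau$, and commutes with Frobenius. So it fixes $y$ as well.

In the basis $gy$, the family is therefore $\bP$-valued. Its Frobenius matrix is $\ell z$, where
$$\ell=y^{-1}c(x)\dot w\,z\phi(y)z^{-1}\equiv\iota_\beta\begin{pmatrix}x&-1\\0&x^{-1}\end{pmatrix}\dot w .$$
Its cocycle $y^{-1}G'_\tau\tau(y)$ lies in $\bP(\cO)$ and is congruent to an element of $\bN^-(\cO)d_\tau$, hence to $d_\tau$. On the other hand, $\rho(\beta^\vee(x)\dot w,\mu)$ has, in the basis $g$, Frobenius matrix $\beta^\vee(x)\dot wz$ and cocycle $\equiv d_\tau$. By \ref{rigid}, it is isomorphic to the Levi part of our fibre.
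\end{proof}

\subsection{Surjectivity}

An element $w\in W_I$ is {\it elliptic} if its fixed space in $X_*(\hT)\otimes\bbQ$ is the annihilator of $I$.

\begin{Th}\label{surjective}
Let $\chi\in\Tv$ and $I\subset\Delta$. There are a lift $\dot w\in\bL_I(k)$ of an elliptic element of $W_I$, a cocharacter $\mu$ of $\bS$ and a point $\xi\in\bbS_I(k)$ such that
$$\big(\rho(t\dot w,\mu),\,t\xi\big)\in\cE^I_\chi\qquad\text{for all }t\in\hT(k).$$
In particular, $h:\cE_\chi\to\bbU$ is surjective.
\end{Th}
\begin{proof}
It suffices to treat $t=1$. Indeed, as $w$ is elliptic, any $t$ can be written $z\,t_1^{-1}w(t_1)$ with $t_1,z\in\hT(k)$ and $z$ central in $\bL_I$. Changing the basis by $t_1$ gives
\begin{equation}\label{twist}
\rho(t\dot w,\mu)\simeq\rho(\dot w,\mu)\unr(z),\qquad t\xi=z\xi,
\end{equation}
and we can apply \ref{basic}(b).

We argue by induction on $I$. For $I=\emptyset$, write $\theta_{\chi,1}=\mu(\omega)\unr(\dot w)$ with $\dot w\in\bS(k)$, and take $\xi=1$. Suppose the assertion holds for $I$, and let $J=I\sqcup\{\alpha\}$. Apply \ref{degenerate} in the group $\bL_J$, and let $\rho_x$ be the fibres of the resulting family. Since $\beta^\vee$ is a positive coroot of $\bL_J$, the map $x\mapsto\beta^\vee(x)\xi$ extends to $\bbA^1\to\bbU_J$. Let $\xi'$ be its value at $0$. For $\lambda\in X_J^+$, one has $e^\lambda(\xi')\neq0$ if and only if $\lambda\in I^\perp$ and $\lan\lambda,\beta^\vee\ran=0$. This says that $\lambda\in J^\perp$, so $\xi'\in\bbS_J$.

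For $x\neq0$, the Levi part of $\rho_x$ and the point $\beta^\vee(x)\xi$ form a point of $\cE_\chi^I$, by induction. We claim that this Levi part is unobstructed in $\bL_J$ for almost all $x$. Write it as in (\ref{twist}), with $t=\beta^\vee(x)$. The element $z$ acts on the graded piece of level $i$ by $\alpha(z)^i$. By Tate duality, only finitely many values of $\alpha(z)$ are obstructed. Let $\lambda\in I^\perp$ be the sum of the roots of $\bN_I\cap\bL_J$. Then $\lambda(z)$ is a fixed power of $\alpha(z)$, and it equals $x^{\lan\lambda,\beta^\vee\ran}$ with $\lan\lambda,\beta^\vee\ran>0$. The claim follows.

By \ref{parabolic}(ii), the morphism $x\mapsto(\rho_x,\beta^\vee(x)\xi)$ sends almost all points, hence all of $\bbA^1$, to $\cE^J_\chi$. Thus $(\rho(\dot s_\beta\dot w,\mu-mw^{-1}\beta^\vee),\xi')\in\cE^J_\chi$.

It remains to see that $s_\beta w$ is elliptic in $W_J$. If $s_\beta wv=v$, then $wv-v$ lies both in $\bbQ\beta^\vee$ and in the span of the coroots of $I$. So $wv=v=s_\beta v$. Hence $v$ is killed by $I$ and by $\beta$, and so by $J$.

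The last assertion follows from \ref{basic}(a), because the $\bbS_I$ are the $\hT$-orbits in $\bbU$.
\end{proof}

\begin{Cor}\label{curves}
For $\alpha\in\Delta$ and $t\in\hT(k)$, there is a morphism $\bbA^1\to\cE_\chi$ whose composite with $h$ is $x\mapsto\alpha^\vee(x)t$.
\end{Cor}
\begin{proof}
Carry out the step from $\emptyset$ to $\{\alpha\}$ in the preceding proof, starting from $(\theta_{\chi,t},t)$.
\end{proof}

\subsection{Where two components meet}

\begin{Prop}\label{GL2family}
Let $1\leq a\leq q-2$. There is a $GL_2$-family over $k[x,y]/(xy)$ whose fibres at $(x,0)$ and $(0,y)$, for $x,y\neq0$, have the respective forms
$$\begin{pmatrix}\unr(x^f)&*\\0&\omega^{-a-\tilde e}\unr(x^{-f})\end{pmatrix},\qquad\begin{pmatrix}\omega^{-a}\unr(y^f)&*\\0&\omega^{-\tilde e}\unr(y^{-f})\end{pmatrix}.$$
\end{Prop}
\begin{proof}
We use $\phi=\varphi$ and all $f$ factors. Write $a=\sum_{j=0}^{f-1}a_jp^j$ with $0\leq a_j\leq p-1$. Define rational numbers $\gamma_j$, $j\in\bbZ/f$, by $p\gamma_{j+1}=\gamma_j+a_j$. Then $\gamma_0=a/(q-1)$, and $0<\gamma_j<1$ because the digits are neither all $0$ nor all $p-1$. Put
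$$P_j=\begin{pmatrix}x&-u^{a_j+e}\\1&yu^{a_j}\end{pmatrix},\qquad g_j=\diag(1,u^{-\gamma_j}).$$
Using $xy=0$, one computes
$$P_j'=\begin{pmatrix}x&-u^{e-\gamma_j}\\u^{\gamma_j}&y\end{pmatrix},\qquad g_j^{-1}\tau(P_j)P_j^{-1}g_j=\begin{pmatrix}z_\tau^{a_j+e}&x(1-z_\tau^{a_j+e})u^{-\gamma_j}\\y(1-z_\tau^{a_j})u^{\gamma_j-e}&1\end{pmatrix}.$$
The second matrix lies in $K_r$ for $r=r_F-e+\min_j\min(\gamma_j,1-\gamma_j)$. The first has determinant $u^e$, so $P'\varphi(K_{r'})P'^{-1}\subset K_{pr'-e}$ for $r'\geq r$. Since $r>r_F-e=e/(p-1)$, Lemma \ref{action} applies. By \ref{rigid} and \ref{tame}, all fibres have determinant $\omega^{-a-\tilde e}$.

Consider a fibre at $(x,0)$ with $x\neq0$, in the basis $g$. On the set of lines spanned by vectors $(1,v)$, $v\in\cO$, Frobenius acts by the contraction
$$v\longmapsto\big(u^{\gamma_j}/(x-u^{e-\gamma_j}\varphi(v_{j+1}))\big)_j .$$
The Galois action preserves this set of lines, so the unique fixed line is Galois stable. It has $v\equiv0$. On it, Frobenius is $\equiv x$ and the cocycle is $\equiv1$. By \ref{rigid}, it is the character $\unr(x^f)$.

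At $(0,y)$ with $y\neq0$, the same argument applies to the lines spanned by $(v,1)$. On the fixed line, Frobenius is $\equiv y$ and the cocycle is $\equiv(\tau(u^{-\gamma_j})/u^{-\gamma_j})_j$. As $\gamma_0=a/(q-1)$, this is the character $\omega^{-a}\unr(y^f)$. The quotient characters are read off from the determinant.
\end{proof}

\begin{Cor}\label{crossing}
Let $\chi\in\Tv$, $\alpha\in\Delta$ and $\xi\in\bbS_{\{\alpha\}}(k)$. There is a parameter $\rho$ such that $(\rho,\xi)$ lies in both $\cE_\chi$ and $\cE_{s_\alpha\chi}$.
\end{Cor}
\begin{proof}
Write $s=s_\alpha$. If $\alpha\circ\chi=1$, then $s\chi=\chi$ and \ref{surjective} applies. Otherwise $\alpha\circ\psi_{\chi,1}=\omega^a$ on $I_F$, with $1\leq a\leq q-2$. Since $\lan\alpha,\eta\ran=1$, the map $\iota_\alpha$ extends to a homomorphism $\iota:GL_2\to\bL_{\{\alpha\}}$ with $\iota(\diag(x,1))=\eta(x)$. Put $\psi^0=\iota(\diag(\varepsilon^{-1},\omega^{-a-\tilde e}))$. Then $\alpha\circ\psi^0=\omega^a$ on $I_F$.

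Choose $t\in\hT(k)$ with $\lambda(t)=e^\lambda(\xi)$ for all $\lambda\in\{\alpha\}^\perp$. After multiplying $t$ by an element of $\alpha^\vee(k^\times)$, we may assume that $\alpha\circ\psi_{\chi,t}=\alpha\circ\psi^0$. Then $\psi_{\chi,t}(\psi^0)^{-1}$ takes values in the center of $\bL_{\{\alpha\}}$. Push out the family \ref{GL2family} along $\iota$ and twist it by this central homomorphism. Away from the origin, the fibres on the two branches are Borel-valued, with torus parts
$$\theta_{\chi,\,\alpha^\vee(x^f)t}\qquad\text{and}\qquad\theta_{s\chi,\,\alpha^\vee(cy^f)s(t)},$$
where $\unr(c)=\omega^{\tilde e}\varepsilon^{-1}$. For almost all $x$ and $y$ these give ordinary pairs for $\bL_{\{\alpha\}}$, of types $\chi$ and $s\chi$. Both $\alpha^\vee(x^f)t$ and $\alpha^\vee(cy^f)s(t)$ tend to $\xi$ at the origin. By \ref{basic}(a), the fibre $\rho$ at the origin has the required property.
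\end{proof}

\section{Application to Hecke algebras}

\subsection{The Hecke algebra of a weight}

\begin{Th}\label{mainB}
The stacks $\cE_\chi$ and $\cC_\chi$ have the same normalization $\widetilde\cC_\chi$, and $h$ induces isomorphisms
$$k[X^+]\simeq\Gamma(\cE_\chi,\cO)\simeq\Gamma(\widetilde\cC_\chi,\cO).$$
In particular $\cH(\sigma)\simeq\Gamma(\widetilde\cC_\chi,\cO)$ for every Serre weight $\sigma$ with highest weight character $\chi$.
\end{Th}
\begin{proof}
The first assertion is \ref{finite}, and the last follows from \ref{satake}. The maps $k[X^+]\to\Gamma(\cE_\chi,\cO)\to\Gamma(\widetilde\cC_\chi,\cO)$ are injective. We must show that any function $g$ on $\widetilde\cC_\chi$ comes from $k[X^+]$.

{\it Step 1.} For $y\in\cE_\chi(k)$, let $g[y]$ be the finite set of values of $g$ at the points above $y$. We claim that $g[\rho,t]\subset g[\theta_{\chi,t},t]$ for every ordinary pair $(\rho,t)$. Conjugating $\rho$ by a strictly dominant cocharacter gives a morphism $\bbA^1\to\cE_\chi$ which is constant with value $(\rho,t)$ on $\bbG_m$ and sends $0$ to $(\theta_{\chi,t},t)$. Pull back $\widetilde\cC_\chi$ to a finite scheme over $\bbA^1$. Each point above $(\rho,t)$ defines a section over $\bbG_m$ on which $g$ is constant. The closure of this section meets the fibre at $0$, which proves the claim.

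{\it Step 2.} The scheme $Y=\hT^\circ\times\bbA^d$ is smooth and dominates $\cE_\chi$, so it maps dominantly to $\widetilde\cC_\chi$. By step 1, the pull-back of $g$ takes finitely many values on each $\{t\}\times\bbA^d$, and is therefore constant there. So it comes from a function $g_0$ on $\hT^\circ$. Since $\widetilde\cC_\chi$ is integral, $g=h^*g_0$ over $\hT^\circ$.

{\it Step 3.} Let $S$ be a smooth connected affine variety, with a morphism $S\to\cE_\chi$ whose image meets $h^{-1}(\hT^\circ)$. The pull-back of $g_0$ is a rational function on $S$. On the finite cover $S\times_{\cE_\chi}\widetilde\cC_\chi$ it extends to the regular function $g$. So it is integral over $\cO(S)$, and hence regular on $S$.

Apply this first to $\hT\to\cE_\chi$, $t\mapsto(\theta_{\chi,t},t)$. It shows that $g_0=\sum_{\lambda\in X}a_\lambda e^\lambda$ is regular on $\hT$. Apply it next to the curves \ref{curves}. It shows that
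$$\sum_\lambda a_\lambda\,\lambda(t)\,x^{\lan\lambda,\alpha^\vee\ran}$$
has no pole at $x=0$, for all $\alpha\in\Delta$ and $t\in\hT^\circ(k)$. By linear independence of characters, $a_\lambda=0$ whenever $\lan\lambda,\alpha^\vee\ran<0$. Thus $g_0\in k[X^+]$ and $g=h^*g_0$.
\end{proof}

\begin{Rem}\label{necessary}
Suppose that some $w\neq1$ in $W$ fixes the restriction of $\theta_{\chi,1}$ to $I_F$. Then $\theta_{\chi,t}$ is conjugate to $\theta_{\chi,w(t)t_0}$ for a constant $t_0$. So $h$ does not factor through $\cC_\chi$, and $\Gamma(\cC_\chi,\cO)$ is a proper subring of $\cH(\sigma)$. This happens for the weight ${\rm Sym}^{p-2}$ of $GL_2(\bbF_p)$, whose component is known not to be normal, cf. \cite{KS24}.
\end{Rem}

\subsection{The center}

\begin{Th}\label{mainA}
Theorem A holds.
\end{Th}
\begin{proof}
(i) The morphism $\pi:\cE\to\cX$ is affine. The reduced stack $\cE$ is covered by the finitely many $\cE_\chi$, which are finite over $\cX$ by \ref{finite}. So $\pi_*\cO_{\cE}$ is a subsheaf of a coherent sheaf, and $\pi$ is finite. The morphism $h$ is surjective by \ref{surjective}.

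(ii) The map $h^*$ is injective, because $\Xi$ is reduced and $h$ is surjective. Let $g$ be a function on $\cE$. By \ref{mainB}, its pull-back to $\cE_\chi$ comes from some $g_\chi\in k[X^+]$. Let $\alpha\in\Delta$ and $\xi\in\bbS_{\{\alpha\}}(k)$, and choose $\rho$ as in \ref{crossing}. Since $j_\chi(\xi)=j_{s_\alpha\chi}(\xi)$, we get
$$g_\chi(\xi)=g\big(\rho,j_\chi(\xi)\big)=g_{s_\alpha\chi}(\xi).$$
By \ref{center}, the tuple $(g_\chi)$ is an element of $Z$. Its pull-back agrees with $g$ on every $\cE_\chi$, hence on $\cE$.

(iii) Let $\bL$ be of type $I$. The points of $\cE$ over $\Xi_{\bL}$ are the images of the points of the $\cE_\chi$ over $\bbS_I$. The two assertions are then \ref{parabolic}(i) and \ref{surjective}.
\end{proof}

\subsection{The case of $GL_n$}

Let $\bH=\hG=GL_n$ and $\eta=(n-1,\dots,1,0)$, with simple roots $\alpha_i=\epsilon_i-\epsilon_{i+1}$.

\begin{Pt}
By \cite[Thms. 5.5.12 and 6.5.1]{EG23}, the irreducible components of $\cX$ are indexed by the Serre weights. Each has a dense open substack of upper triangular representations whose diagonal characters have prescribed restrictions to $I_F$. Call a weight {\it non-Steinberg} if no simple coroot pairs to $p-1$ with its highest weight at all embeddings of $\bbF_q$. For such a weight, the unramified parts of the diagonal characters define a dominant morphism to $\hT$. Moreover, the inertial characters give a bijection between these weights and $\Tv$.

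A non-Steinberg component thus contains a dense set of ordinary points of one type $\chi$. So it is contained in the irreducible stack $\cC_\chi$, and is equal to it. Therefore the $\cC_\chi$ are exactly the non-Steinberg components, and \ref{mainB} computes the functions on their normalizations.
\end{Pt}

We finally make \ref{surjective} explicit. Let $\omega_l$ be the fundamental character of $I_F$ defined by $\varpi^{1/(q^l-1)}$. For every $\chi$ there is $\mu\in\bbZ^n$ with $\theta_{\chi,1}=\mu(\omega)$ on $I_F$ and $1\leq\mu_i-\mu_{i+1}\leq q-1$ for all $i$. So the following applies to all points of $\Xi$.

\begin{Prop}\label{explicit}
Let $I\subset\Delta$. Let $\mu\in\bbZ^n$ satisfy $\theta_{\chi,1}=\mu(\omega)$ on $I_F$, and $1\leq\mu_i-\mu_{i+1}\leq q-1$ for $\alpha_i\in I$. Over every point of $\bbS_I(k)$, the stack $\cE_\chi$ contains a direct sum $\bigoplus_B\rho_B$ indexed by the blocks $B=\{a+1,\dots,a+l\}$ of $\bL_I$. Here $\rho_B$ is induced from a character of the Galois group of the unramified extension of $F$ of degree $l$, whose restriction to inertia is
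$$\omega_l^{\,\mu_{a+1}+q\mu_{a+2}+\dots+q^{l-1}\mu_{a+l}}.$$
\end{Prop}
\begin{proof}
Run the induction of \ref{surjective}, adding the roots of $I$ in increasing order. We show that one can always take $\beta=\alpha$ and $m=0$, so that $\mu$ never changes. We may assume that the current block is $\{1,\dots,l\}$ and that $\alpha=\alpha_l$. This root has maximal level, as the group is of type $A$. On the current block $w=s_{\alpha_{l-1}}\cdots s_{\alpha_1}$, so that $w^i\alpha=\epsilon_{l-i}-\epsilon_{l+1}$, with the index $l-i$ read cyclically in $\{1,\dots,l\}$. Hence $0<\lan w^i\alpha,\mu\ran\leq(i+1)(q-1)$, and the second inequality is strict for $i\geq l$. It follows that
$$0<\lan\alpha,b\ran=\sum_{i\geq0}q^{-i-1}\lan w^i\alpha,\mu\ran<(q-1)\sum_{i\geq0}(i+1)q^{-i-1}=\frac q{q-1}\leq r_F,$$
as required. On a completed block $\{1,\dots,l\}$, the element $w$ is an $l$-cycle, and the last coordinate of $b$ is $(\mu_1+q\mu_2+\dots+q^{l-1}\mu_l)/(q^l-1)$. We conclude by \ref{tame}.
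\end{proof}

\begin{Rem}
Let $F$ be unramified. The parameters of \cite[4.4]{S26} are built from weights $\lambda+\eta$. In the standard system of representatives used there, $\lambda$ has entries in $[0,q-2]$ and is dominant on each block. Then $\mu=\lambda+\eta$ satisfies the inequalities of \ref{explicit}, and those parameters are of the form described in the proposition. For $F=\bbQ_p$ they lie on $\cE_\chi$ with $\psi_{\chi,1}=\lambda(\omega)$ on $I_F$. For $f>1$ the label $\chi$ is shifted, because we twist by $\eta(\varepsilon)$ where loc.\ cit.\ twists by $\eta(\omega)$.
\end{Rem}

\end{document}
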